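\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.3cm]{geometry}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\bt}{\mathbf t}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\bD}{\mathbf D}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dto}{\xrightarrow{d}}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\Right}{Right}
\DeclareMathOperator{\Left}{Left}
\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}
\title{The height of trees with a given degree sequence\\ and an exact criterion for their convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a necessary and sufficient condition for uniform plane trees with a given degree sequence to converge to an Inhomogeneous Continuum Random Tree in the Gromov--Hausdorff--Prohorov topology. The same condition characterises the uniform convergence of their height processes. We construct the limiting height process from the excursion with exchangeable increments, for all admissible parameters. We also show that, for every degree sequence, the height of the tree differs from an explicit deterministic number by at most the order of a typical distance, and we identify the limit law of the difference. The proofs rest on an exact description of repeated leaf removal.
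\end{abstract}

\section{Introduction}

Since the work of Aldous \cite{Ald}, scaling limits of random trees have usually been proved in two steps. One first studies the subtree spanned by finitely many random vertices. One then shows that no part of the tree is far from such a subtree. For trees with prescribed degrees the first step is understood. In this paper we determine exactly when the second step can be carried out, and what the height of the tree is when it cannot.

Let $\mathbf s=(N_i,i\ge0)$ be a degree sequence, so that $V:=\sum_iN_i=1+\sum_iiN_i<\infty$. Let $\bt$ be uniform among the rooted plane trees in which $N_i$ vertices have $i$ children for each $i$. We list the numbers of children as $d(1)\ge\dots\ge d(V)$ and set
\[
\sigma^2=\sum_{i=1}^Vd(i)(d(i)-1),\qquad \ell=V/\sigma .
\]
We always exclude the case $\sigma=0$, in which $\bt$ is a path. Thus $\sqrt2\le\sigma<V$. Our results involve the following deterministic quantities:
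\[
g(x)=\frac1V\sum_{i=1}^V\big(1-(1-x)^{d(i)}\big),\qquad
\Phi(x)=\sum_{i=1}^V\big((1-x)^{d(i)}-1+d(i)x\big),\qquad x\in[0,1],
\]
\[
q(0)=1,\qquad q(k+1)=g(q(k)),\qquad h=\min\{k\ge0:q(k)\le1/\sigma\}.
\]
Note that $q(k)$ is the probability that a Galton--Watson tree with offspring law $(N_i/V,i\ge0)$ reaches generation $k$. When we consider a sequence $(\mathbf s_n,n\ge1)$, all these objects carry an index $n$.

\subsection{Scaling limits of trees}

We consider the following hypotheses, as $n\to\infty$.
\begin{enumerate}[label=(\textbf{A.\arabic*})]
\item\label{A1} \textbf{Size.} $\sigma_n\to\infty$.
\item\label{A2} \textbf{Hubs.} $d_n(i)/\sigma_n\to\theta_i$ for every $i\ge1$. We then put $\theta_0=(1-\sum_{i\ge1}\theta_i^2)^{1/2}$.
\item\label{A3} \textbf{Unbounded variation.} Either $\theta_0>0$ or $\sum_{i\ge1}\theta_i=\infty$.
\end{enumerate}

The Inhomogeneous Continuum Random Tree (Inhomogeneous CRT) with parameter $\theta=(\theta_i,i\ge0)$ is built as follows \cite{AP,CP}. Take a Poisson process of intensity $\theta_0^2\,dy\,dy'$ on $\{(y,y'):0<y'<y\}$. For each $i\ge1$, take an independent Poisson process $\xi_{i,1}<\xi_{i,2}<\cdots$ of rate $\theta_i$, and add the points $(\xi_{i,j},\xi_{i,1})$, $j\ge2$. List all the points as $(y_r,y_r')$, with $y_1<y_2<\cdots$. Starting from $[0,y_1]$ rooted at $0$, glue $(y_r,y_{r+1}]$ at $y'_r$ for each $r$. The completion of the result is $(\cT_\theta,r_\theta,\rho_\theta)$. We set
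\[
\cN(\lambda)=\#\{r:y_r\le\lambda\},\qquad
\Psi(\lambda)=\EE\,\cN(\lambda)=\frac{\theta_0^2\lambda^2}2+\sum_{i\ge1}\big(e^{-\theta_i\lambda}-1+\theta_i\lambda\big).
\]
Under \ref{A3}, $\cT_\theta$ carries a probability measure $\mu_\theta$ with full support. Moreover, the matrix of distances between $0,y_1,y_2,\dots$ has the same law as the matrix of distances between $\rho_\theta$ and i.i.d.\ samples from $\mu_\theta$; see \cite{AP} and \cite[Theorem 3.1]{BR1}. The tree $\cT_\theta$ is almost surely compact if and only if $\int_1^\infty d\lambda/\Psi(\lambda)<\infty$ \cite[Theorem 3.3]{BR1}.

We equip $\bt_n$ with its graph distance $r_n$, its root $\rho_n$ and the uniform measure $\mu_n$ on its vertices. Convergence to the Brownian CRT was studied by Broutin and Marckert \cite{BM} and by Marzouk \cite{Mar}. Berzunza Ojeda, Holmgren and Th\'evenin \cite[Theorem 1]{BHT} proved that the subtrees spanned by random vertices, divided by $\ell_n$, converge to those of $\cT_\theta$ when $\theta_0>0$ and $\sum_i\theta_i<\infty$. Blanc-Renaudie \cite{BR2} independently obtained Gromov-weak convergence under \ref{A1}--\ref{A3}. He also proved Gromov--Hausdorff--Prohorov convergence under a sufficient condition which, up to constants in the integrand, reads
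\begin{equation}\label{BRcond}
\lim_{K\to\infty}\limsup_{n\to\infty}\int_K^{\sigma_n}\frac{d\lambda}{\Phi_n(\lambda/\sigma_n)}=0 .
\end{equation}
Our main result gives the exact condition. We write $\Ht$ for the height of a tree. The rescaled height process is $H_n(t)=|u(\lfloor V_nt\rfloor)|/\ell_n$, $t\in[0,1]$, where $u(0),\dots,u(V_n-1)$ are the vertices of $\bt_n$ in lexicographical order, $u(V_n)=\rho_n$, and $|u|$ is the generation of $u$.

\begin{theorem}\label{T1}
Suppose that $\mathbf s_n$ satisfies \ref{A1}--\ref{A3}. Then the following are equivalent.
\begin{enumerate}[label=(\textbf{C.\arabic*})]
\item\label{C1} For every $\delta>0$, $\ \limsup_n\sigma_n\,q_n(\lfloor\delta\ell_n\rfloor)<\infty$.
\item\label{C2} $h_n/\ell_n\to\int_1^\infty d\lambda/\Psi(\lambda)$, and this integral is finite.
\item\label{C3} $H_n$ converges in distribution in $\bD([0,1],\mathbb R)$ to a continuous process.
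\item\label{C4} $\cT_\theta$ is compact and $(\bt_n,\ell_n^{-1}r_n,\rho_n,\mu_n)\dto(\cT_\theta,r_\theta,\rho_\theta,\mu_\theta)$ for the Gromov--Hausdorff--Prohorov topology.
\item\label{C5} The sequence $(\bt_n,\ell_n^{-1}r_n)$ is tight for the Gromov--Hausdorff topology.
\item\label{C6} $\Ht(\cT_\theta)<\infty$ almost surely and $\Ht(\bt_n)/\ell_n\dto\Ht(\cT_\theta)$.
\end{enumerate}
\end{theorem}

Condition \ref{C1} is the analogue of the condition of Duquesne and Le Gall \cite[Theorem 2.3.1]{DLG} for Galton--Watson forests. We show in Section \ref{compare} that \eqref{BRcond} is equivalent to \ref{C1} together with $\log\sigma_n=o(\ell_n)$, and that it is not necessary. The hypotheses \ref{A2} and \ref{A3} lose no generality, in the following sense.

\begin{corollary}\label{Cor1}
Suppose that $\sigma_n\to\infty$ and $L_n\to\infty$. Suppose that $(\bt_n,L_n^{-1}r_n)$ converges in distribution, for the Gromov--Hausdorff topology, to a compact space that is not almost surely a point. Then the limit is distributed as $(\cT_\theta,\alpha r_\theta)$, for some deterministic $\alpha>0$ and some $\theta$ satisfying \ref{A3}.
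\end{corollary}

\subsection{The height process}

Let $W_n$ be the \L ukasiewicz path of $\bt_n$: $W_n(0)=0$, and $W_n(i+1)-W_n(i)+1$ is the number of children of $u(i)$. Put $X_n(t)=W_n(\lfloor V_nt\rfloor)/\sigma_n$. Under \ref{A1}--\ref{A3}, it is shown in \cite[Theorem 3]{BHT} that
\begin{equation}\label{Luk}
X_n\dto X\quad\text{in }\bD([0,1],\mathbb R).
\end{equation}
Here $X$ is the Vervaat transform of the bridge $\theta_0B(t)+\sum_i\theta_i(\mathbf 1_{\{\chi_i\le t\}}-t)$, where $B$ is a Brownian bridge and the $\chi_i$ are independent uniform variables. The process $X$ has no negative jumps.

Aldous, Miermont and Pitman \cite{AMP} constructed the height process of $\cT_\theta$ from $X$ when $\theta_0>0$ and $\sum_i\theta_i<\infty$. The general case is raised as an open problem in \cite{BHT} and in \cite{Wang}. For $\theta_0=0$, Wang \cite{Wang} recovers the distances between sampled points by counting large branch points. In the opposite direction, Blanc-Renaudie \cite{BR3} defines a height process starting from a compact plane Inhomogeneous CRT. We use a single formula, in the spirit of the local time approximations of \cite[Chapter 1]{DLG}. For $\eps>0$ and a c\`adl\`ag function $f$, let
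\[
\Lambda_\eps f(t)=f(t)-\sum_{0<s\le t}\Big(\inf_{[s,t]}f-f(s-)-\eps\Big)_+,\qquad
\gamma(\eps)=\frac12\Big(1-\sum_{i\ge1}(\theta_i-\eps)_+^2\Big).
\]
Only jumps larger than $\eps$ contribute to the first sum. Let $L^0$ be the space of measurable functions on $[0,1]$, with the topology of convergence in measure.

\begin{theorem}\label{T2}
Suppose that $\mathbf s_n$ satisfies \ref{A1}--\ref{A3}. As $\eps\downarrow0$, $\Lambda_\eps X/\gamma(\eps)$ converges in probability in $L^0$ to a process $H$, and the following hold.
\begin{enumerate}[label=(\roman*)]
\item $(X_n,H_n)\dto(X,H)$ in $\bD([0,1],\mathbb R)\times L^0$.
\item Let $(U_i)$ be i.i.d.\ uniform on $[0,1]$ and independent of the rest, and let $I_{ij}$ be the closed interval with endpoints $U_i,U_j$. Jointly with (i), and jointly over $i\ne j$,
\[
\big(H_n(U_i),\inf_{I_{ij}}H_n\big)\dto\big(H(U_i),\essinf_{I_{ij}}H\big).
\]
The numbers $H(U_i)$ and $H(U_i)+H(U_j)-2\essinf_{I_{ij}}H$ are distributed as the heights and mutual distances of i.i.d.\ samples from $\mu_\theta$ in $\cT_\theta$.
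\item $H$ has a continuous version if and only if $\int_1^\infty d\lambda/\Psi(\lambda)<\infty$. Under \ref{C1}, the convergence in (i) holds in $\bD([0,1],\mathbb R)^2$.
\end{enumerate}
\end{theorem}

When $\theta_0>0$ we have $\gamma(\eps)\to\theta_0^2/2$, and we recover the formula of \cite{AMP}. Part (ii) extends \cite[Theorem 5]{BHT} to all $\theta$ satisfying \ref{A3}.

\subsection{The height}

Upper bounds for $\Ht(\bt)$ were obtained by Addario-Berry and Donderwinkel \cite{AD} and by Blanc-Renaudie \cite{BR2}, who conjectured that his bound is optimal up to constant factors and additive logarithmic terms. The next result locates the height up to $O(\ell)$, with no hypothesis on the degrees.

\begin{theorem}\label{T3}
There are universal constants $c,C>0$ such that, for every degree sequence and every $1\le\lambda\le\sigma$,
\[
\PP\big(h-C\ell(1+\log\lambda)\le\Ht(\bt)\le h+C\ell\lambda\big)\ge1-Ce^{-c\Phi(\lambda/\sigma)}\ge1-Ce^{-c\lambda/3}.
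\]
Moreover, $\EE|\Ht(\bt)-h|\le C\ell$ and $ch\le\EE\Ht(\bt)\le Ch$.
\end{theorem}

The deterministic term in the bound of \cite{BR2} is of order $h+\log\sigma$ (Section \ref{compare}), so that term is optimal in the conjectured sense. The fluctuations around $h$ have a limit law, whether or not the trees are tight.

\begin{theorem}\label{T4}
Suppose that $\mathbf s_n$ satisfies \ref{A1}--\ref{A2} and that $\ell_n\to\infty$, which is automatic under \ref{A3}. Then
\[
\frac{\Ht(\bt_n)-h_n}{\ell_n}\dto Y_\theta:=\int_0^\infty\Big(\frac1{1+\cN(\lambda)}-\frac{\mathbf 1_{\{\lambda\ge1\}}}{\Psi(\lambda)}\Big)d\lambda ,
\]
and the integral converges absolutely almost surely.
\end{theorem}

If $\theta_1=1$, then $Y_\theta$ is the sum of a constant, an exponential variable and an independent Gumbel variable. Hence the terms $\lambda$ and $\log\lambda$ in Theorem \ref{T3} cannot be improved in general. We also obtain the law of the height of the limit.

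\begin{corollary}\label{Cor2}
If $\int_1^\infty d\lambda/\Psi(\lambda)<\infty$, then $\displaystyle\Ht(\cT_\theta)\overset d=\int_0^\infty\frac{d\lambda}{1+\cN(\lambda)}$.
\end{corollary}

\subsection{Organization of the paper}

Section \ref{S2} describes two encodings of $\bt$ by a random word. In Section \ref{S3} we use the first to prove Theorems \ref{T3} and \ref{T4}. In Section \ref{S4} we use the second to construct the height process. Section \ref{S5} combines them to prove Theorem \ref{T1} and the remaining statements.

\paragraph{Notation.} The constants $c,C$ are universal and may change from line to line. We write $a\asymp b$ if $ca\le b\le Ca$. We write $w\prec u$ if $w$ is a strict ancestor of $u$, and $u\wedge v$ for the most recent common ancestor of $u$ and $v$. The index $n$ is sometimes dropped within proofs.

\section{Plane trees and their encodings}\label{S2}

Label the vertices by $1,\dots,V$ so that vertex $i$ has $d(i)$ children. By the cycle lemma there are $(V-1)!$ such labelled plane trees, and forgetting the labels of a uniform one gives $\bt$. We call the pair $(i,j)$, for $1\le j\le d(i)$, a \emph{slot owned by $i$}. It is \emph{occupied} by the $j$-th child of $i$. There are $V-1$ slots.

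Let $\pi=(\pi_1,\dots,\pi_{V-1})$ be a uniform ordering of the slots, and let $A_j$ be the owner of $\pi_j$. An index $j$ is a \emph{repeat} if $A_j\in\{A_1,\dots,A_{j-1}\}$. Set
\[
G(m)=\#\{A_1,\dots,A_m\},\qquad \rep(m)=m-G(m),\qquad G(-1)=G(0)=0 .
\]
Both $G$ and $\rep$ are non-decreasing. A union bound over pairs gives
\begin{equation}\label{rep}
\EE\rep(m)\le\binom m2\frac{\sigma^2}{(V-1)(V-2)} .
\end{equation}
For $1\le m\le V-1$, define
\[
z^m_0=m+1,\qquad z^m_{k+1}=G(z^m_k-1),\qquad\text{and write}\quad z_k=z_k^{V-1}.
\]

\paragraph{Leaf removal.} For a rooted tree $\tau$, let $Z_k(\tau)$ be the number of vertices whose subtree has height at least $k$. These are the vertices that survive $k$ rounds of leaf removal, and $\Ht(\tau)=\min\{k:Z_k(\tau)\le1\}$. The next lemma uses a version of the Pr\"ufer-type codes that delete leaves layer by layer, due to Neville \cite{Nev} and to Deo and Micikevicius \cite{DM}.

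\begin{lemma}\label{L1}
The sequences $(Z_k(\bt),k\ge0)$ and $(z_k,k\ge0)$ have the same law.
\end{lemma}

\begin{proof}
List the vertices of a labelled plane tree by decreasing height of their subtrees, breaking ties by label. The root comes first. Let $\pi_j$ be the slot occupied by the $(j+1)$-st vertex. The set $B_k$ of vertices counted by $Z_k$ consists of the first $Z_k$ vertices of the list. A vertex belongs to $B_{k+1}$ if and only if it has a child in $B_k$. Hence $B_{k+1}=\{A_1,\dots,A_{Z_k-1}\}$, and $Z_{k+1}=G(Z_k-1)$.

By induction, $\pi$ determines all the sets $B_k$, hence the list, hence the tree. The map from trees to orderings is therefore an injection between two sets of size $(V-1)!$. So it is a bijection, and $\pi$ is uniform.
\end{proof}

\paragraph{Line breaking.} We next recall the Foata--Fuchs encoding \cite{FF}, in the form used in \cite{BR2}; see also \cite{AD}. Let $v_1,\dots,v_V$ be a uniform ordering of the labels, independent of the tree. Let $\bt^{(p)}$ be the subtree spanned by the root and $v_1,\dots,v_p$. Explore the edges of the path from the root to $v_1$, then those of the path from $\bt^{(1)}$ to $v_2$, and so on. Let $\pi_j$ now be the slot corresponding to the $j$-th edge, and let $\bt[m]$ be the subtree formed by the first $m$ edges.

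Let $F_m$ be the tree on $\{0,\dots,m\}$, rooted at $0$, in which the parent of $j$ is $\min\{i:A_i=A_j\}-1$. Let $\mathcal B_m$ be the event that one of $v_1,\dots,v_{1+\rep(m)}$ occurs among $A_1,\dots,A_m$.

\begin{lemma}\label{L2}
The ordering $\pi$ just defined is uniform and independent of $(v_i)$. Moreover:
\begin{enumerate}[label=(\roman*)]
\item Outside $\mathcal B_m$, we have $\bt[m]\subset\bt^{(1+\rep(m))}$, and the rooted tree $\bt[m]$ is isomorphic to $F_m$. If $j\le m$ is the $r$-th repeat, then $v_r$ corresponds to the vertex $j-1$ of $F_m$.
\item The sequences $(Z_k(F_m),k\ge0)$ and $(z^m_k,k\ge0)$ have the same law.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix the ordering $(v_i)$. Let $c_0=A_1$ be the root, and let $c_j$ be the vertex occupying $\pi_j$. At step $j$ the exploration is heading for the first $v_i$ outside $\{c_0,\dots,c_{j-1}\}$. If $c_j$ is not this target, then $A_{j+1}=c_j$. If it is the target, then $j=V-1$ or $A_{j+1}\in\{c_0,\dots,c_j\}$. Hence $c_j=A_{j+1}$ when $j<V-1$ and $A_{j+1}\notin\{c_0,\dots,c_{j-1}\}$, and otherwise $c_j$ is the target. So $\pi$ determines the tree, and the map is again a bijection.

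Outside $\mathcal B_m$, this rule shows by induction on $j\le m$ that $c_{j-1}=A_j$ if $j$ is not a repeat, and that $c_{j-1}=v_r$ if $j$ is the $r$-th repeat. The parent of $c_j$ is $A_j$, and the target at step $m$ is $v_{1+\rep(m)}$. This gives (i).

For (ii), condition on the multiset $\{A_1,\dots,A_m\}$. The word $A_1\cdots A_m$ is then a uniform arrangement of it. The multiplicities, completed by $1+\rep(m)$ zeros, form the child sequence of a tree with $m+1$ vertices. Apply the bijection above to this child sequence, with an ordering that starts with the leaves. By (i), $F_m$ has the shape of a uniform tree with this child sequence. Lemma \ref{L1} now gives (ii).
\end{proof}

By \eqref{rep} and independence, if $\sigma_n\to\infty$ and $m=\lfloor K\ell_n\rfloor$, then
\begin{equation}\label{Bm}
\lim_{n\to\infty}\PP(\mathcal B_m)=0,\qquad\limsup_{n\to\infty}\PP(\rep(m)\ge p)\le K^2/p .
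\end{equation}
Indeed, $\PP(\mathcal B_m)\le\PP(\rep(m)\ge p)+pm/V_n$ for every $p$, and $m/V_n\to0$.

\section{The height of trees with a given degree sequence}\label{S3}

\subsection{Preliminary estimates}

Put $\phi(x)=x-g(x)=(x+\Phi(x))/V$. The function $g$ is increasing and concave with $g(0)=0$. Also $\Phi(0)=\Phi'(0)=0$, and $\Phi''$ is non-negative and non-increasing with $\Phi''(0)=\sigma^2$. Hence, for $0<x\le x'\le1$,
\begin{equation}\label{scal}
1\le\frac{g(x')}{g(x)}\le\frac{x'}x,\qquad
\frac{x'}x\le\frac{\Phi(x')}{\Phi(x)}\le\Big(\frac{x'}x\Big)^2,\qquad
\frac{x'}x\le\frac{\phi(x')}{\phi(x)}\le\Big(\frac{x'}x\Big)^2 .
\end{equation}
We have $(1-x)^d-1+dx\ge\binom d2x^2-\binom d3x^3$ and $d(i)-2\le\sigma$, so $\Phi(1/\sigma)\ge1/3$. Therefore
\begin{equation}\label{Phi}
\Phi(x)\le\min(Vx,\sigma^2x^2/2)\quad\text{for all }x,\qquad\Phi(x)\ge\sigma x/3\quad\text{for }x\ge1/\sigma .
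\end{equation}
In particular $g(x)\le xe^{-1/(3\ell)}$ for $x\ge1/\sigma$, which gives
\begin{equation}\label{hk}
h\le k+1+3\ell\log_+(\sigma q(k))\qquad\text{for every }k\ge0 .
\end{equation}

We generate $\pi$ by giving the slots i.i.d.\ uniform marks in $[0,1]$ and sorting them. Let $M(x)$ be the number of slots with mark at most $x$. Let $D(x)=G(M(x))$ and $R(x)=\rep(M(x))$. Then
\[
\EE M(x)=(V-1)x,\qquad\EE D(x)=Vg(x),\qquad\EE R(x)=\Phi(x).
\]

We use the following inequality of McDiarmid and Reed \cite{MR}; see also \cite{BLM}. Let $F\ge0$ be a function of independent variables, and let $F_s$ be its infimum over the $s$-th variable. If $F-F_s\le1$ for all $s$ and $\sum_s(F-F_s)\le2F$, then
\begin{equation}\label{MR}
\PP(|F-\EE F|\ge t)\le2\exp\Big(-\frac{t^2}{4(\EE F+t)}\Big),\qquad t>0 .
\end{equation}
This applies to $M(x)$, $D(x)$ and $R(x)$. For $R(x)$, note that a vertex with $b\ge2$ marks in $[0,x]$ contributes $b-1$ to $F$ and $b\le2(b-1)$ to the sum, while other vertices contribute to neither.

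\begin{lemma}\label{L3}
Let $\beta\ge1$. With probability at least $1-Ce^{-c\beta}$, for each $F\in\{M,D,R\}$ and all $x\in[0,1]$,
\[
|F(x)-\EE F(x)|\le4\beta^{1/4}\max(\EE F(x),\beta)^{3/4}.
\]
\end{lemma}

\begin{proof}
The function $\EE F$ is continuous and increasing, and $F(1)$ is a deterministic integer. For each integer $j\in[\beta,F(1)]$, choose $x_j$ with $\EE F(x_j)=j$. By \eqref{MR}, $|F(x_j)-j|\le\beta^{1/4}j^{3/4}$ for all these $j$, except with probability at most $\sum_{j\ge\beta}2e^{-\sqrt{\beta j}/8}\le Ce^{-c\beta}$. If $\EE F(x)\ge\lceil\beta\rceil$, the claim follows by comparing $x$ with the neighbouring points $x_j$, since $F$ is non-decreasing. Otherwise both $F(x)$ and $\EE F(x)$ lie in $[0,2\lceil\beta\rceil]\subset[0,4\beta]$.
\end{proof}

\subsection{Concentration of the height}

The next proposition says that $z_k$ follows $Vq(k)$ until it reaches order $\ell$. The errors do not grow along the iteration because $g$ is $1$-Lipschitz in logarithmic coordinates.

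\begin{proposition}\label{P1}
There are universal constants $C_0,C_1\ge1$ with the following property. For every $a\in[1/\sigma,1]$, with probability at least $1-Ce^{-c\Phi(a)}$,
\begin{enumerate}[label=(\roman*)]
\item $\big|\log\big(z_k/(Vq(k))\big)\big|\le C_1(a/q(k))^{1/4}$ for all $k$ such that $q(k)\ge C_0a$;
\item $z_k\le CV\max(q(k),a)$ for all $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work on the event of Lemma \ref{L3} with $\beta=3\Phi(a)\ge1$. All implicit constants are universal. Put $\eta(x)=(a/x)^{1/4}$. By \eqref{scal} and \eqref{Phi},
\begin{equation}\label{beta}
\beta\le3\eta(x)^4Vx\quad\text{for }x>0,\qquad\beta\le3\eta(x)^4\Phi(x)\quad\text{for }x\ge a .
\end{equation}

\emph{One step of the iteration.} Let $B$ be a large universal constant. Let $z\le V$ be an integer such that $x:=z/V\ge Ba$. Choose $x'$ with $M(x')=z-1$. By \eqref{beta}, $1\le\beta\le3\eta(x)^4z$. The bound on $M(x')$ first gives $(V-1)x'\le2z$, since $B$ is large, and then $x'=x(1+O(\eta(x)))$. By \eqref{scal}, both $g(x')/g(x)$ and $\Phi(x')/\Phi(x)$ equal $1+O(\eta(x))$.

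The bound on $R(x')$ and \eqref{beta} give
\[
z-G(z-1)=1+R(x')=V\phi(x)\big(1+O(\eta(x))\big).
\]
Since $z=Vg(x)+V\phi(x)$, this means that
\begin{equation}\label{slow}
G(z-1)=Vg(x)+O\big(\eta(x)V\phi(x)\big).
\end{equation}
On the other hand $G(z-1)=D(x')$, so the bound on $D(x')$ and \eqref{beta} give
\begin{equation}\label{fast}
G(z-1)\le CV\max(g(x),a),\qquad G(z-1)=Vg(x)\big(1+O(\eta(g(x)))\big)\quad\text{if }g(x)\ge a .
\end{equation}
We use \eqref{slow} when $\phi(x)\le x/2$ and \eqref{fast} when $\phi(x)>x/2$. As $\eta(x)\le\eta(g(x))$, we obtain in both cases
\begin{equation}\label{step}
\Big|\log\frac{G(z-1)}{Vg(x)}\Big|\le C\,\eta(g(x))\frac{\phi(x)}x\qquad\text{whenever }g(x)\ge Ba .
\end{equation}

\emph{Induction.} Let $e_k=|\log(z_k/(Vq(k)))|$, so that $e_0=0$. Suppose that $e_k\le\log2$ and $q(k+1)\ge2Ba$, and put $x=z_k/V$. By \eqref{scal}, $|\log(g(x)/q(k+1))|\le e_k$, so $g(x)\ge Ba$. Also $\phi(x)/x\le2\phi(q(k))/q(k)$. Hence \eqref{step} gives, for a universal $C'\ge1$,
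\[
e_{k+1}\le e_k+C'\eta(q(k+1))\Big(1-\frac{q(k+1)}{q(k)}\Big)\le e_k+4C'\big(\eta(q(k+1))-\eta(q(k))\big),
\]
where we used $1-s\le4(1-s^{1/4})$ for $s\in[0,1]$. Take $C_1=4C'$, and take $C_0\ge2B$ with $C_1C_0^{-1/4}\le\log2$. By induction, $e_k\le C_1\eta(q(k))\le\log2$ as long as $q(k)\ge C_0a$. This is (i).

Let $k^*$ be the first index with $q(k^*)<C_0a$. For $k<k^*$, (ii) follows from (i). If $k^*=0$, then $z_0\le C_0Va$. Otherwise we apply the first bound of \eqref{fast} with $z=z_{k^*-1}$, for which $g(x)\le2q(k^*)$, and get $z_{k^*}\le CVa$. Since $(z_k)$ is non-increasing, (ii) follows.
\end{proof}

Taking $a=\min(\lambda/\sigma,1)$ with $\lambda$ large, we obtain two consequences, valid for any degree sequences and any integers $k_n$:
\begin{equation}\label{cons}
\frac{z_{k_n}}{V_nq_n(k_n)+\ell_n}\ \text{ is tight};\qquad
\frac{z_{k_n}}{V_nq_n(k_n)}\xrightarrow{\PP}1\quad\text{if }\sigma_nq_n(k_n)\to\infty .
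\end{equation}

\begin{proof}[Proof of Theorem \ref{T3}]
By Lemma \ref{L1} we may take $\Ht(\bt)=\min\{k:z_k\le1\}$. Work on the event of Proposition \ref{P1} with $a=\lambda/\sigma$. By (ii), $z_h\le C\ell\lambda$. The sequence $(z_k)$ is strictly decreasing while positive, so $\Ht(\bt)\le h+C\ell\lambda$. With $k^*$ as above, (i) shows that $z_k>0$ for $k<k^*$. Hence, by \eqref{hk},
\[
\Ht(\bt)\ge k^*-1\ge h-2-3\ell\log(C_0\lambda).
\]
Together with \eqref{Phi}, this proves the tail bound. We always have $\Ht(\bt)<\ell\sigma$ and $h\le1+3\ell\log\sigma$. Integrating the tail therefore gives $\EE|\Ht(\bt)-h|\le C\ell$.

By \eqref{Phi}, $\phi\le2/V$ on $[0,\sqrt2/\sigma]$. Since $g$ is increasing, $q(k)\ge\sqrt2/\sigma-2k/V$, and so $h\ge\ell/5$. Thus $\EE\Ht(\bt)\le Ch$. Finally, let $m=\lceil\ell/4\rceil$. If $\rep(m)=0$, then $z_m\ge z^m_m=1$ and $\Ht(\bt)\ge m$. If $m\ge2$, then $\ell>4$ and $V\ge6$, so the right side of \eqref{rep} is at most $1/8$. Hence
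\begin{equation}\label{low}
\PP(\Ht(\bt)\ge\ell/4)\ge1/2 .
\end{equation}
It follows that $\EE\Ht(\bt)\ge\max(h-C\ell,\ell/8)\ge ch$.
\end{proof}

\subsection{The limit law}

The following lemma is essentially contained in \cite{CP} and \cite{BR2}. We include its short proof.

\begin{lemma}\label{L4}
Suppose that \ref{A1}--\ref{A2} hold. Then $\Phi_n(\lambda/\sigma_n)\to\Psi(\lambda)$ locally uniformly, and \ref{A3} implies $\ell_n\to\infty$. Let $j_r$ be the $r$-th repeat, and let $i_r$ be the first index with $A_{i_r}=A_{j_r}$. If $\ell_n\to\infty$, then $(j_r/\ell_n,i_r/\ell_n)_{r\ge1}\dto(y_r,y_r')_{r\ge1}$.
\end{lemma}

\begin{proof}
Choose $I_n\to\infty$ so slowly that $\sum_{i\le I_n}d(i)(d(i)-1)/\sigma^2\to\sum_{i\ge1}\theta_i^2$. Note that $d(I_n)/\sigma\to0$. Splitting the sum at $I_n$, we see that
\[
\sigma^{-2}\Phi''(\lambda/\sigma)\to\theta_0^2+\sum_{i\ge1}\theta_i^2e^{-\theta_i\lambda}=\Psi''(\lambda)
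\]
boundedly, which gives the first claim. By \eqref{Phi}, $\liminf\ell_n\ge\Psi(\lambda)/\lambda$ for all $\lambda>0$, and this ratio is unbounded under \ref{A3}.

Let $\xi^n_{i,1}<\xi^n_{i,2}<\cdots$ be the marks of the slots of $i$, multiplied by $\sigma$. Consider the points $(\xi^n_{i,j},\xi^n_{i,1})$ with $j\ge2$. These families are independent for distinct $i$. For fixed $i$, the marks converge to a Poisson process of rate $\theta_i$. The expected number of points coming from $I<i\le I_n$, with first coordinate at most $\lambda$, is at most $\lambda^2\sum_{i>I}\theta_i^2+o(1)$. This is small for large $I$.

The probability that some $i>I_n$ has $\xi^n_{i,3}\le\lambda$ is at most $\lambda^3d(I_n)/\sigma\to0$. The densities of the points $(\xi^n_{i,2},\xi^n_{i,1})$, $i>I_n$, are uniformly small. Their sum at $(y,y')$ is
\[
\sum_{i>I_n}d(i)(d(i)-1)\sigma^{-2}(1-y/\sigma)^{d(i)-2},
\]
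which tends to $\theta_0^2$ locally uniformly. By the Poisson limit theorem, the whole point process converges to $\{(y_r,y_r')\}$. Finally, the slot with mark $\lambda/\sigma$ has rank $M(\lambda/\sigma)$, and $M(\lambda/\sigma)/\ell_n\to\lambda$ locally uniformly in probability when $\ell_n\to\infty$.
\end{proof}

In particular $\Psi(\lambda)\ge\lambda/3$ for $\lambda\ge1$. We also need to compare an iteration with an integral.

\begin{lemma}\label{L5}
Let $\Delta$ be positive and non-decreasing on $[a,x_0]$. Define $x_{k+1}=x_k-\Delta(x_k)$ until the first index $\tau$ with $x_\tau\le a$. Then
\[
\tau-1\le\int_a^{x_0}\frac{dx}{\Delta(x)}\le\tau+\frac{\Delta(x_0)}{\Delta(a)} .
\]
\end{lemma}

\begin{proof}
For $k<\tau$, put $\bar x_{k+1}=\max(x_{k+1},a)$. The integral over $[\bar x_{k+1},x_k]$ is at least $1$ if $k\le\tau-2$. It is always at most
\[
\frac{\Delta(x_k)}{\Delta(\bar x_{k+1})}\le1+\frac{\Delta(x_k)-\Delta(\bar x_{k+1})}{\Delta(a)} .
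\]
Summing over $k$ gives both bounds.
\end{proof}

Let $\kappa(K)=\min\{k:q(k)\le K/\sigma\}$, so that $h=\kappa(1)$. Suppose that \ref{A1}--\ref{A2} hold and $\ell_n\to\infty$, and fix $K>1$. For large $n$ we have $g(K/\sigma)\le q(\kappa(K))\le K/\sigma$. Moreover $V\phi(\lambda/\sigma)\to\Psi(\lambda)$ locally uniformly, so $\sigma\phi(K/\sigma)\to0$. Lemma \ref{L5} with $\Delta=\phi$, together with \eqref{scal}, then gives
\begin{equation}\label{kappa}
\sigma_nq_n(\kappa_n(K))\to K,\qquad\frac{h_n-\kappa_n(K)}{\ell_n}\to\int_1^K\frac{d\lambda}{\Psi(\lambda)} .
\end{equation}

\begin{proof}[Proof of Theorem \ref{T4}]
The inequality \eqref{MR} for $R(\lambda/\sigma_n)$ passes to the limit $\cN(\lambda)$. Apply the Borel--Cantelli lemma at the points where $\Psi$ is an integer, and use monotonicity. This shows that almost surely $\cN(\lambda)=\Psi(\lambda)+O(\Psi(\lambda)^{3/4})$ as $\lambda\to\infty$. The integrand defining $Y_\theta$ is therefore $O(\Psi(\lambda)^{-5/4})=O(\lambda^{-5/4})$, which is integrable at infinity.

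Fix a large $K$, and put $k=\kappa_n(K)$ and $\zeta_n=z_k/\ell_n$. Apply Proposition \ref{P1} with $a=\sqrt K/\sigma_n$. By \eqref{kappa}, for large $n$ we have $|\zeta_n-K|\le CK^{7/8}\le K/2$ with probability at least $1-Ce^{-c\sqrt K}$.

Let $\cN_n(\lambda)=\rep(\lfloor\lambda\ell_n\rfloor)$. By Lemma \ref{L4}, the jump times of $\cN_n$ converge in distribution to those of $\cN$. On the event above, apply Lemma \ref{L5} with $\Delta(z)=1+\rep(\lfloor z\rfloor-1)$, $a=1$ and $x_0=z_k$. We obtain
\[
\Big|\frac{\Ht(\bt_n)-k}{\ell_n}-\int_0^K\frac{d\lambda}{1+\cN_n(\lambda)}\Big|
\le\frac{C(1+\cN_n(2K))}{\ell_n}+\frac{CK^{7/8}}{1+\cN_n(K/2)} .
\]
The right side tends to $0$ in probability as $n\to\infty$ and then $K\to\infty$, because $\cN\sim\Psi$ and $\Psi(\lambda)\ge\lambda/3$. Subtracting \eqref{kappa} and using \cite[Theorem 3.2]{Bil} completes the proof.
\end{proof}

\section{The height process}\label{S4}

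From now on we assume \ref{A1}--\ref{A3}, unless stated otherwise. For fixed $p$, the vertices $v_1,\dots,v_p$ may be replaced by i.i.d.\ uniform vertices at a total variation cost of at most $p^2/V_n$. We do so without further comment.

\subsection{Subtrees spanned by random vertices}

The tree $F_m$ is obtained by cutting a path at the repeats $j_r$ and gluing each new branch at $i_r-1$. Almost surely no $y'_r$ is one of the $y_s$, so distances in the line-breaking construction are continuous at the limiting points. Lemma \ref{L2}(i), \eqref{Bm} and Lemma \ref{L4} thus recover the known convergence \cite{BR2}
\begin{equation}\label{GW}
\ell_n^{-1}\big(r_n(v_i,v_j)\big)_{0\le i,j\le p}\dto\big(r_\theta(y_i,y_j)\big)_{0\le i,j\le p},\qquad\text{where }v_0=\rho_n,\ y_0=0 .
\end{equation}
These distances determine the spanned subtree. Since $\mu_\theta$ has full support, it follows that for all $p_1\ge1$ and $\delta>0$,
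\begin{equation}\label{dense}
\lim_{p\to\infty}\limsup_{n\to\infty}\PP\Big(\max_{u\in\bt_n^{(p_1)}}\min_{1\le j\le p}r_n(u,v_j)>\delta\ell_n\Big)=0 .
\end{equation}

For $w\prec u$, let $b(w,u)$ be the number of children of $w$ that lie to the right of the path from $w$ to $u$. Then $W_n(i)=\sum_{w\prec u(i)}b(w,u(i))$. For $j<i$, the number $\min_{j<l\le i}W_n(l)-W_n(j)$ equals $b(u(j),u(i))$ if $u(j)\prec u(i)$, and is negative otherwise. Consequently, for $t<1$,
\begin{equation}\label{Lam}
\Lambda_\eps X_n(t)=S_\eps\big(u(\lfloor V_nt\rfloor)\big),\qquad\text{where}\quad S_\eps(u)=\sum_{w\prec u}\min\big(b(w,u)/\sigma_n,\eps\big).
\end{equation}
We have $2\gamma(\eps)\ge\theta_0^2+\eps\sum_{i\ge1}\theta_i\mathbf 1_{\{\theta_i\ge\eps\}}$. Hence \ref{A3} implies that $\eps/\gamma(\eps)\to0$ as $\eps\downarrow0$.

The next lemma plays the role of the law of large numbers along an ancestral line used in \cite{BM,Mar,BHT}.

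\begin{lemma}\label{L6}
For all $p\ge1$ and $\delta>0$,
\[
\lim_{\eps\downarrow0}\limsup_{n\to\infty}\PP\Big(\max_{u\in\bt_n^{(p)}}\Big|\frac{S_\eps(u)}{\gamma(\eps)}-\frac{|u|}{\ell_n}\Big|>\delta\Big)=0 .
\]
\end{lemma}

\begin{proof}
By a union bound we may take $p=1$. Give the slot $(i,j)$ the weight $\omega(i,j)=\min((d(i)-j)/\sigma,\eps)$. In the encoding of Lemma \ref{L2}, the value of $S_\eps$ at the ancestor of $v_1$ in generation $m$ is $\Sigma_m=\omega(\pi_1)+\dots+\omega(\pi_m)$. Now
\[
\ell_n\EE\,\omega(\pi_1)=\frac V{V-1}\Big(\frac12-\frac1\sigma\sum_i\sum_{b=0}^{d(i)-1}\Big(\frac b\sigma-\eps\Big)_+\Big)\longrightarrow\gamma(\eps),
\]
because at most $\eps^{-2}$ indices $i$ contribute to the sum. The slots are sampled without replacement, so $\operatorname{Var}\Sigma_m\le m\,\eps\,\EE\,\omega(\pi_1)$. Therefore, for each $\lambda>0$,
\[
\limsup_{n\to\infty}\EE\big(\Sigma_{\lfloor\lambda\ell_n\rfloor}/\gamma(\eps)-\lambda\big)^2\le\lambda\eps/\gamma(\eps),
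\]
which tends to $0$ with $\eps$. Since $\Sigma_m$ is non-decreasing in $m$, this convergence in probability is uniform for $\lambda$ in compact sets. The claim follows because $|v_1|/\ell_n$ is tight by \eqref{GW}.
\end{proof}

For $w\prec u$, consider the children of the vertices $w'$ with $w\prec w'\prec u$ that lie to the right of the path from $w$ to $u$. Let $\Right(w,u)$ be the union of the subtrees rooted at these children. Define $\Left(w,u)$ symmetrically.

\begin{lemma}\label{L7}
Fix $p\ge1$ and $\delta>0$. Let $\mathcal E_n(\eta)$ be the event that there are $w\prec u$ in $\bt_n^{(p)}$ with $|u|-|w|\ge4\delta\ell_n$ and $\#\Right(w,u)\le\eta V_n$. Then $\lim_{\eta\downarrow0}\limsup_n\PP(\mathcal E_n(\eta))=0$.
\end{lemma}

\begin{proof}
Choose $\eps$ so small that $\eps\le\delta\gamma(\eps)$ and the upper limit in Lemma \ref{L6} is as small as we wish. Outside the event of that lemma, any $w\prec u$ in $\bt_n^{(p)}$ with $|u|-|w|\ge4\delta\ell_n$ satisfy
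\[
\frac1{\sigma_n}\sum_{w\prec w'\prec u}b(w',u)\ge S_\eps(u)-S_\eps(w)-\eps\ge\delta\gamma(\eps).
\]
The vertices of $\Right(w,u)$ are consecutive in lexicographical order. Over this block, $W_n$ decreases by exactly $\sum_{w\prec w'\prec u}b(w',u)$. So on $\mathcal E_n(\eta)$ there are times $s\le t\le s+\eta$ with $X_n(s)-X_n(t)\ge\delta\gamma(\eps)$. By \eqref{Luk}, and since $X$ has no negative jumps, the probability of this tends to $0$ as $n\to\infty$ and then $\eta\downarrow0$.
\end{proof}

\subsection{Construction of the limit}

\begin{proof}[Proof of Theorem \ref{T2}, except (iii)]
The map $\Lambda_\eps$ commutes with increasing homeomorphisms of $[0,1]$. It is also continuous for the uniform norm, since for paths close to $f$ only the finitely many times with $f(s)-f(s-)>\eps/2$ contribute. Hence it is continuous from $\bD([0,1],\mathbb R)$ to itself, and so to $L^0$.

Metrize $L^0$ by $\varrho(f,f')=\int_0^1\min(|f-f'|,1)$. By \eqref{Lam} and Lemma \ref{L6},
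\[
e(\eps):=\limsup_{n\to\infty}\EE\,\varrho\big(\Lambda_\eps X_n/\gamma(\eps),H_n\big)\longrightarrow0\qquad\text{as }\eps\downarrow0 .
\]
By \eqref{Luk} and the triangle inequality, $\EE\,\varrho(\Lambda_\eps X/\gamma(\eps),\Lambda_{\eps'}X/\gamma(\eps'))\le e(\eps)+e(\eps')$. Thus $\Lambda_\eps X/\gamma(\eps)$ is Cauchy in probability and has a limit $H$. Part (i) follows from \cite[Theorem 3.2]{Bil}.

We turn to (ii). By (i), the pairs $(U_j,H_n(U_j))$, $j\le p$, converge jointly with $(X_n,H_n)$ to the pairs $(U_j,H(U_j))$. As $p\to\infty$, the minimum of $H(U_j)$ over those $j\le p$ with $U_j\in I_{12}$ tends almost surely to $\essinf_{I_{12}}H$. The indices $j=1,2$ cause no trouble, since $U_1$ and $U_2$ are almost surely points of approximate continuity of $H$.

Take $v_j=u(\lfloor V_nU_j\rfloor)$, assume by symmetry that $U_1<U_2$, and let $w=v_1\wedge v_2$. Then $\ell_n\inf_{I_{12}}H_n\in\{|w|,|w|+1\}$. It therefore suffices to prove the following claim for each $\delta>0$: with probability tending to $1$ as $n\to\infty$ and then $p\to\infty$, some $j\le p$ satisfies $U_j\in I_{12}$ and $|v_j|\le|w|+8\delta\ell_n$.

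If $|v_1|\le|w|+8\delta\ell_n$, take $j=1$. Otherwise let $u$ be the ancestor of $v_1$ in generation $|w|+\lceil4\delta\ell_n\rceil$. The set $\Right(w,u)$ lies strictly between $v_1$ and $v_2$ in lexicographical order. By Lemma \ref{L7}, we can choose $\eta$ and then $p_1$ so that, outside an event of arbitrarily small probability, this set has more than $\eta V_n$ vertices and contains some $v_j$ with $3\le j\le p_1$. This $v_j$ lies in one of the subtrees forming $\Right(w,u)$, and the root of that subtree has generation at most $|u|$.

If $|v_j|\le|w|+8\delta\ell_n$, we are done. If not, consider the ancestor of $v_j$ in generation $|w|+\lceil6\delta\ell_n\rceil$. By \eqref{dense}, with probability close to $1$ for large $p$, it is within distance $\delta\ell_n$ of some $v_l$ with $l\le p$. For large $n$, $v_l$ then belongs to the same subtree and $|v_l|\le|w|+8\delta\ell_n$. This proves the claim.

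Finally, $r_n(v_i,v_j)/\ell_n$ differs from $H_n(U_i)+H_n(U_j)-2\inf_{I_{ij}}H_n$ by at most $2/\ell_n$. The last assertion of (ii) thus follows from \eqref{GW}.
\end{proof}

\section{Gromov--Hausdorff--Prohorov convergence}\label{S5}

\subsection{The two directions of the criterion}

To show that $\bt_n$ is close to $\bt_n[m]$, we compare the effect of leaf removal on the two trees. Their profiles $(Z_k)$ are ordered and have almost the same law, so they must be close.

\begin{proposition}\label{P2}
Under \ref{C1}, for every $\delta>0$,
\[
\lim_{p\to\infty}\limsup_{n\to\infty}\PP\Big(\max_{u\in\bt_n}r_n(u,\bt_n^{(p)})>\delta\ell_n\Big)=0 .
\]
\end{proposition}

\begin{proof}
Let $j=\lfloor\delta\ell_n/4\rfloor$, $k=2j$ and $m=\lfloor K\ell_n\rfloor$. In this proof, limits are taken as $n\to\infty$ and then $K\to\infty$. By \ref{C1} and \eqref{cons}, $z_{\lfloor\eps\ell_n\rfloor}/\ell_n$ is tight for every $\eps>0$. In particular $z_j/\ell_n$ is tight, and the index $\tau=\min\{i:z_i\le m+1\}$ satisfies $\tau/\ell_n\to0$ in probability.

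Since $G$ is non-decreasing, $z_{k+\tau}\le z^m_k\le z_k$. Since $z\mapsto z-G(z-1)$ is non-decreasing, the differences $z_i-z_{i+1}$ are non-increasing in $i$. Hence
\[
0\le z_k-z^m_k\le\tau(z_k-z_{k+1})\le\tau z_j/j ,
\]
and $(z_k-z_k^m)/\ell_n\to0$ in probability. By Lemma \ref{L1}, Lemma \ref{L2} and \eqref{Bm},
\begin{equation}\label{gap}
\EE\big[e^{-Z_k(\bt_n[m])/\ell_n}-e^{-Z_k(\bt_n)/\ell_n}\big]=\EE\big[e^{-z^m_k/\ell_n}-e^{-z_k/\ell_n}\big]+o(1)\longrightarrow0 .
\end{equation}
The variable in the first expectation is non-negative, because $\bt_n[m]\subset\bt_n$.

Suppose that some vertex is at distance more than $\delta\ell_n\ge2k$ from $\bt_n[m]$. Its ancestors at distances $k,\dots,2k$ from it lie outside $\bt_n[m]$ and are counted by $Z_k(\bt_n)$. So $Z_k(\bt_n)\ge Z_k(\bt_n[m])+k$, and the variable in the first expectation of \eqref{gap} is at least $e^{-Z_k(\bt_n)/\ell_n}(e^{k/\ell_n}-1)$. As $Z_k(\bt_n)/\ell_n$ is tight and $k/\ell_n\to\delta/2$, the probability that such a vertex exists tends to $0$.

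Finally, for fixed $K$, Lemma \ref{L2}(i) and \eqref{Bm} show that $\bt_n[m]\subset\bt_n^{(p)}$ with probability at least $1-K^2/p-o(1)$.
\end{proof}

The converse direction needs none of \ref{A1}--\ref{A3}.

\begin{lemma}\label{L8}
Let $L_n\to\infty$, and suppose that $(\bt_n,L_n^{-1}r_n)$ is tight for the Gromov--Hausdorff topology. Then, for every $\delta>0$, the sequence $V_nq_n(\lfloor\delta L_n\rfloor)/(L_n+\ell_n)$ is bounded.
\end{lemma}

\begin{proof}
Let $k=\lfloor\delta L_n\rfloor$, and let $J_n$ be the number of vertices whose subtree has height exactly $k$. These subtrees are disjoint. Choosing a highest vertex in each gives $J_n$ points at mutual distances at least $2k$. So $J_n$ is tight, and so is $\Ht(\bt_n)/L_n$. Every vertex counted by $Z_k(\bt_n)$ lies on the path from the root to one of these points. Hence $Z_k(\bt_n)\le J_n(\Ht(\bt_n)+1)$, and $Z_k(\bt_n)/L_n$ is tight. If the sequence in the statement tended to infinity along a subsequence, this would contradict the second part of \eqref{cons}.
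\end{proof}

We also need to know that \ref{C1} can always be achieved when the limit is compact.

\begin{lemma}\label{L9}
If $\int_1^\infty d\lambda/\Psi(\lambda)<\infty$, then there are degree sequences satisfying \ref{A1}--\ref{A3} with this $\theta$, and also \ref{C1}.
\end{lemma}

\begin{proof}
Condition \ref{A3} holds, since otherwise $\Psi(\lambda)\le\lambda\sum_{i}\theta_i$ and the integral diverges. Take one vertex with $\lfloor n\theta_i\rfloor$ children for each $i\ge1$ with $n\theta_i\ge2$. Add
\[
\Big\lceil\frac{n^2}2\Big(\theta_0^2+\sum_{i\ge1}\theta_i^2\mathbf 1_{\{n\theta_i<2\}}\Big)\Big\rceil
\]
vertices with two children, and complete with leaves. Then $\sigma_n\sim n$, and \ref{A2} holds. For $d\ge2$, $x\in[0,1]$ and $y\ge0$ we have
\begin{equation}\label{asymp}
(1-x)^d-1+dx\asymp\min(dx,d^2x^2),\qquad e^{-y}-1+y\asymp\min(y,y^2).
\end{equation}
Hence $V_n\phi_n(x)\ge c\Psi(nx)$ on $[0,1]$. Lemma \ref{L5} then gives $\limsup_n\kappa_n(K)/\ell_n\le C\int_K^\infty d\lambda/\Psi(\lambda)$. This tends to $0$ as $K\to\infty$, which implies \ref{C1}.
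\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{T1}]
\ref{C1}$\Leftrightarrow$\ref{C2}. Since $q_n$ is decreasing, \ref{C1} says that $\lim_{K\to\infty}\limsup_n\kappa_n(K)/\ell_n=0$. By \eqref{kappa}, this is equivalent to \ref{C2}. Here we used only \ref{A1}, \ref{A2} and $\ell_n\to\infty$.

\ref{C1}$\Rightarrow$\ref{C3}. Fix $\delta>0$. Suppose that every vertex is within $\delta\ell_n$ of $\bt_n^{(p)}$ and that $\mathcal E_n(\eta)$ fails. Let $w\prec u$ with $|u|-|w|\ge5\delta\ell_n$, and let $u'$ be the last vertex of $\bt_n^{(p)}$ on the path from the root to $u$. Then $|u'|-|w|\ge4\delta\ell_n$, so
\[
\#\Right(w,u)\ge\#\Right(w,u')>\eta V_n .
\]
By Proposition \ref{P2} and Lemma \ref{L7}, this conclusion holds for all such pairs with probability tending to $1$, as $n\to\infty$ and then $\eta\downarrow0$. The mirror image of $\bt_n$ has the same law as $\bt_n$, so the same is true for $\Left$.

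Now let $0\le i<i'\le V_n$ with $i'-i\le\eta V_n$, and let $w=u(i)\wedge u(i')$. The sets $\Right(w,u(i))$ and $\Left(w,u(i'))$, when defined, lie strictly between the positions $i$ and $i'$. So both $|u(i)|-|w|$ and $|u(i')|-|w|$ belong to $[0,5\delta\ell_n)$, and the two generations differ by less than $5\delta\ell_n$. As $H_n(0)=0$, the sequence $(H_n)$ is tight in $\bD([0,1],\mathbb R)$ and its limit points are continuous. By Theorem \ref{T2}(i), $H$ has a continuous version and $(X_n,H_n)\dto(X,H)$ in $\bD([0,1],\mathbb R)^2$.

\ref{C3}$\Rightarrow$\ref{C4}. By Theorem \ref{T2}(i) the limit is a version of $H$, and we may assume that $H_n\to H$ uniformly almost surely. Let $\cT_H$ be the compact real tree coded by $H$, equipped with the image of Lebesgue measure. This measure has full support. Match $u(\lfloor V_nt\rfloor)$ with the point of $\cT_H$ coded by $t$. This correspondence matches the roots, supports a coupling of the two measures, and has distortion at most $4\|H_n-H\|_\infty+2/\ell_n$. So the rescaled trees converge to $\cT_H$ for the Gromov--Hausdorff--Prohorov topology.

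By \eqref{GW}, the root and i.i.d.\ samples have the same distance matrices in law in $\cT_H$ and in $\cT_\theta$. These laws determine the law of a random rooted metric measure space with full support (see \cite{GPW}). Hence $\cT_H\overset d=\cT_\theta$.

\ref{C4}$\Rightarrow$\ref{C5} and \ref{C4}$\Rightarrow$\ref{C6} are immediate. Lemma \ref{L8} with $L_n=\ell_n$ gives \ref{C5}$\Rightarrow$\ref{C1}.

\ref{C6}$\Rightarrow$\ref{C2}. By Theorem \ref{T4}, $h_n/\ell_n$ is bounded. By \eqref{kappa}, $J:=\int_1^\infty d\lambda/\Psi(\lambda)$ is then finite. The sequence given by Lemma \ref{L9} satisfies \ref{C1}, hence \ref{C2} and \ref{C6}. Applying Theorem \ref{T4} to it, we find that
\begin{equation}\label{htlaw}
\Ht(\cT_\theta)\overset d=Y_\theta+J .
\end{equation}
For the original sequence, any limit point $J'$ of $h_n/\ell_n$ satisfies $\Ht(\cT_\theta)\overset d=Y_\theta+J'$. So $J'=J$.
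\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor2} and Theorem \ref{T2}(iii)]
The derivation of \eqref{htlaw} used only $J<\infty$, and \eqref{htlaw} is Corollary \ref{Cor2}. In proving \ref{C1}$\Rightarrow$\ref{C3} we showed that, under \ref{C1}, $H$ has a continuous version and the convergence holds in $\bD([0,1],\mathbb R)^2$. The law of $H$ depends only on $\theta$. So, by Lemma \ref{L9}, $H$ has a continuous version whenever $J<\infty$. Conversely, if $H$ has a continuous version, then Theorem \ref{T2}(ii) shows as above that $\cT_\theta\overset d=\cT_H$ is compact. Then $J<\infty$ by \cite[Theorem 3.3]{BR1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor1}]
By \eqref{low} and tightness, $\ell_n/L_n$ is bounded. Suppose that it tends to $0$ along a subsequence. For each $\delta>0$, Lemma \ref{L8} and \eqref{hk} give
\[
h_n\le\delta L_n+O\big(\ell_n\log(L_n/\ell_n)\big)=(\delta+o(1))L_n
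\]
along it. Then $\EE\Ht(\bt_n)=o(L_n)$ by Theorem \ref{T3}, and the limit is a point, contrary to our assumption.

We may therefore pass to a subsequence along which $\ell_n/L_n\to\alpha\in(0,\infty)$. By a diagonal argument we may also assume \ref{A2}. Now \ref{C5} holds, and Lemma \ref{L8} gives \ref{C1}. Since $\ell_n\to\infty$, \ref{C2} follows. The finiteness of the integral forces \ref{A3}, and Theorem \ref{T1} identifies the limit.
\end{proof}

\subsection{Comparison with the earlier criterion}\label{compare}

The results of \cite{BR2} are stated in terms of $\psi(\lambda)=(\lambda/\sigma)\sum_i(d(i)-1)(1-e^{-d(i)\lambda/\sigma})$. By \eqref{asymp} and \eqref{Phi}, $\psi(\lambda)\asymp\Phi(\lambda/\sigma)\asymp V\phi(\lambda/\sigma)$ for $1\le\lambda\le\sigma$. Hence, for $1\le K\le\sigma$, $\ell\int_K^\sigma d\lambda/\psi(\lambda)\asymp\int_{K/\sigma}^1dx/\phi(x)$. We claim that
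\begin{equation}\label{cmp}
\max\big(\kappa(K)-1,\log(\sigma/K)\big)\le\int_{K/\sigma}^1\frac{dx}{\phi(x)}\le4\kappa(K)+2\log(\sigma/K).
\end{equation}
The lower bound follows from Lemma \ref{L5} and $\phi(x)\le x$. For the upper bound, note that $\{x:\phi(x)\le x/2\}$ is an interval $[0,x^*]$, by \eqref{scal}. Its complement contributes at most $2\log(\sigma/K)$. For $k<\kappa(K)$, the part of $[q(k+1),q(k)]$ lying in $[0,x^*]$ is contained in $[g(x),x]$, where $x=\min(q(k),x^*)$. This interval has length $\phi(x)$, and on it $\phi\ge\phi(x/2)\ge\phi(x)/4$. So it contributes at most $4$, which proves \eqref{cmp}.

By \eqref{cmp}, condition \eqref{BRcond} holds if and only if \ref{C1} holds and $\log\sigma_n=o(\ell_n)$. Also, the term $\ell\int_1^\sigma d\lambda/\psi(\lambda)$ in the height bound of \cite{BR2} is of order $h+\log\sigma$.

For an example, take $n$ vertices with $d=2^n$ children each, all other vertices being leaves. Then $\sigma_n\sim d\sqrt n$, $\ell_n\sim\sqrt n$ and $\theta=(1,0,0,\dots)$, so \eqref{BRcond} fails. However, $q_n(1)\le1/d$, and $\phi_n(x)\ge cdx^2$ for $x\le1/d$. This gives $q_n(k)\le C/(dk)$ for $k\ge1$. Thus \ref{C1} holds, and these trees converge to the Brownian CRT for the Gromov--Hausdorff--Prohorov topology.

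\end{document}
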